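\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsfonts}

\newtheorem{theo}{Theorem}
\newtheorem{prob}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\qed}{\hspace*{\fill} \rule{7pt}{7pt}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ex}{\mathrm{ex}}

\title{A Solution of Ruzsa's Problem Regarding the Limiting Density of Solution-Free Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a finite family $\F$ of systems of linear equations with integer
coefficients, let $\ex(n,\F)$ be the size of the largest subset of
$\{1,\ldots,n\}$ that contains no solution of any of the systems.
Ruzsa [Acta Arith. 1995] asked, for a single equation, whether
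$\ex(n,\F)/n$ always tends to a limit. Candela and Sisask answered the
analogous question modulo a prime. We answer Ruzsa's question by
showing that the limit exists for every finite family of systems,
homogeneous or not.
\end{abstract}

\section{Introduction}\label{intro}

One of the first facts in extremal graph theory is that the Tur\'an
density of a graph or hypergraph exists. The proof is an averaging
argument: a random subset of the vertices of a large example is a
smaller example of the same expected density. The same argument works
for subsets of $[n]=\{1,\ldots,n\}$ avoiding a translation invariant
system of equations, and Szemer\'edi's theorem \cite{Sz} shows that the
limiting density is then zero. For a system that is not translation
invariant there is nothing to average over. The extremal sets may
depend on the sizes of the integers, on their residues, and on finer
arithmetic structure, and it is not clear that a good example in $[n]$
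says anything about $[n']$.

Removal lemmas make such a comparison easier, since they allow us to
settle for an example in $[n']$ with few solutions rather than none.
Green \cite{Green} proved a removal lemma for one equation, and
conjectured that it extends to systems. Shapira \cite{Sh}, and
independently Kr\'al', Serra and Vena \cite{KSV}, proved this by
introducing auxiliary variables that turn the solutions into copies of
a fixed hypergraph, and then applying the hypergraph removal lemma.
Throughout the paper a {\em system} is $Mx=b$, where $M$ is an
$\ell\times p$ integer matrix of rank $\ell$ and $b\in\Z^{\ell}$.

\begin{theo}[Shapira \cite{Sh}; Kr\'al', Serra and Vena \cite{KSV}]\label{removal}
For every system $Mx=b$ and $\delta>0$ there is an $\epsilon>0$ such
that any $X\subseteq[n]$ with at most $\epsilon n^{p-\ell}$ solutions
$x\in X^p$ can be made free of solutions by deleting at most $\delta n$
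of its elements.
\end{theo}

In this paper we use Theorem \ref{removal} to study the following
quantity.

\begin{definition}[Extremal Function]
For a family $\F$ of systems, $\ex(n,\F)$ is the largest size of a set
$X\subseteq[n]$ such that no system in $\F$ has a solution all of whose
entries lie in $X$.
\end{definition}

Ruzsa \cite{Ruzsa} began the systematic study of this function for
non-invariant equations, and raised the following question.

\begin{prob}[Ruzsa \cite{Ruzsa}]\label{ruzsa}
Let $\F$ consist of one linear equation. Does $\ex(n,\F)/n$ converge?
\end{prob}

The limit is known to exist in cases where one can describe the
extremal sets. Examples are $x+y=kz$ and some other equations in three
variables \cite{BHKLS,Heg}, and configurations such as $\{x,2x,3x\}$
\cite{GSW}. To our knowledge Problem \ref{ruzsa} has remained open even
for equations in three variables; see Hegarty and Ognissanti \cite{HO}
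for a recent discussion. More is known modulo a prime. Following Croot
\cite{Croot}, who proved a convergence result for the minimum number of
3-term progressions, Candela and Sisask obtained the following.

\begin{theo}[Candela and Sisask \cite{CS1}]
For a finite family of homogeneous equations, each in at least three
variables, the largest density of a solution-free subset of $\Z_P$
converges as $P\to\infty$ through the primes.
\end{theo}

In \cite{CS2} they extended this to systems of finite complexity, that
is, systems in which no two variables are forced to be proportional.
See also Altman \cite{Altman}, who gave a counting lemma valid for all
such systems. These results concern cyclic groups and do not apply to
intervals.

We answer Problem \ref{ruzsa} affirmatively, in the generality of
Theorem \ref{removal}. In particular we make no assumption on the
complexity of the systems.

\begin{theo}[Main Result]\label{main}
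For every finite family $\F$ of systems $Mx=b$, the limit
$\lim_{n\to\infty}\ex(n,\F)/n$ exists. The same is true if only
solutions with distinct entries are forbidden.
\end{theo}

Section \ref{overview} deduces Theorem \ref{main} from a stronger
statement, which says that the solution counts of any coloring of one
long interval can be reproduced in any other long interval. It also
reduces that statement to the case of non-degenerate
systems. This case is Lemma \ref{mainstep}, which is proved in
Section \ref{secmain}. Section \ref{concluding} contains further
consequences and some open problems.

\section{Proof Overview}\label{overview}

We follow the scheme of \cite{Croot,CS1,CS2}: move an extremal example
to another ground set while approximately preserving the number of
solutions, and then apply a removal lemma. In order to deal with
degenerate systems we will have to move colorings and not only sets.

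Fix a finite set $A$ of colors. A {\em statistic} is a function that
assigns a real number to each coloring $\chi:[n]\to A$, for every $n$.
A system $Mx=b$ and colors $a_1,\ldots,a_p\in A$ define the statistic
\begin{equation}\label{stat}
T(\chi)=n^{-(p-\ell)}\,\big|\{x\in[n]^p~:~Mx=b,\ \chi(x_j)=a_j
\mbox{ for all } j\}\big|\;.
\end{equation}

\begin{definition}[Transference Property]
A finite list of statistics has the {\em transference property} if for
every $\epsilon>0$ there is an $n_0$ such that the following holds for
all $n,n'\geq n_0$. For every coloring $\chi$ of $[n]$ there is a
coloring $\chi'$ of $[n']$ with $|T(\chi)-T(\chi')|\leq\epsilon$ for
every $T$ in the list.
\end{definition}

\begin{theo}\label{transfer}
Every finite list of statistics of the form (\ref{stat}) has the
transference property.
\end{theo}

\paragraph{Proof of Theorem \ref{main}:} Given $\delta>0$, take
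$\epsilon\leq\delta$ so that Theorem \ref{removal} holds for each
system in $\F$ with $\delta/|\F|$ in place of $\delta$. Regard a set as
a 2-coloring, and apply Theorem \ref{transfer} to the statistics that
count the solutions, within the set, of the systems in $\F$ and of the
equation $x_1=x_2$. The last of these is the density of the set. Let
$n,n'\geq n_0$. From an extremal subset of $[n]$ we obtain
$X'\subseteq[n']$ of density at least $\ex(n,\F)/n-\epsilon$, with at
most $\epsilon(n')^{p-\ell}$ solutions of each system. Deleting at most
$\delta n'$ elements of $X'$ destroys all of them. Hence
$$
\ex(n',\F)/n'\geq\ex(n,\F)/n-2\delta\;,
$$
and by symmetry $\ex(n,\F)/n$ is a Cauchy sequence.

Suppose now that only solutions with distinct entries are forbidden. A
system that forces two variables to be equal is then irrelevant, and we
discard it. Every other system has $O(n^{p-\ell-1})$ solutions in
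$[n]^p$ with a repeated entry. By Theorem \ref{removal}, the two
extremal functions of the remaining family differ by $o(n)$. $\qed$

\bigskip

The generalized von Neumann inequality we will use requires the variables to be
pairwise non-proportional. The next definition isolates this case. An
{\em affine form} is a polynomial of degree at most one with integer
coefficients.

\begin{definition}[Non-degenerate Statistic]\label{nondeg}
Let $\psi_1,\ldots,\psi_k$ be affine forms on $\Z^m$, $m\geq1$, whose
linear parts are non-zero, pairwise non-proportional, and span the dual
of $\Q^m$. Let $I_1,\ldots,I_k\subseteq(0,1]$ be intervals, and let
$w_1,\ldots,w_k$ belong to a finite set $W$ of colors. These define the
{\em non-degenerate statistic} whose value at $\omega:[n]\to W$ is
$$
\tau(\omega)=n^{-m}\,\big|\{z\in\Z^m~:~\psi_j(z)/n\in I_j \mbox{ and }
\omega(\psi_j(z))=w_j \mbox{ for all } j\}\big|\;.
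$$
\end{definition}

\begin{lemma}\label{mainstep}
Every finite list of non-degenerate statistics has the transference
property.
\end{lemma}

In \cite{Sh}, an equation such as $x_2=3x_1+1$ is eliminated by giving
each variable its own set and intersecting two of these sets. This is
not enough here, because the sets that we get back in $[n']$ must all
come from a single coloring. We will instead pack the colors of
affinely related integers into one larger color. The following claim
tells us how to do the packing. It is a Rokhlin-type statement, which
we prove by Broder's trick of taking a random minimum \cite{Broder}.

\begin{claim}\label{rokhlin}
For every finite set $C$ of positive integers and $0<\epsilon<1$ there
are a finite set $S$ of positive integers, a function
$\sigma:(0,\infty)\to S$ with finitely many discontinuities, and a
finite union of intervals $E$ of measure at most $\epsilon$, such that
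$\sigma(cx)=c\,\sigma(x)$ for all $c\in C$ and $x\in(0,1]\setminus E$.
\end{claim}

\paragraph{Proof:} Let $S$ consist of the products $\prod q^{e_q}$,
where $q$ ranges over the primes that divide some element of $C$ and
$0\leq e_q<R$. For large $R$ we have
$|S\,\triangle\,c^{-1}S|\leq\epsilon|S|/(2|C|)$ for all $c\in C$. Choose
$\theta>1$ smaller than the ratio of any two distinct elements of
$S\cup\bigcup_{c\in C}c^{-1}S$, the larger divided by the smaller. Let
$h$ be the random function on $(0,\infty)$ that takes independent
uniform values in $[0,1]$ on the intervals $[\theta^i,\theta^{i+1})$,
$i\in\Z$. For $\epsilon/2\leq x\leq\max C$ let $\sigma(x)$ be the
$s\in S$ minimizing $h(x/s)$, and elsewhere put $\sigma(x)=1$.

Fix $x\in[\epsilon/2,1]$ and $c\in C$. The values $h(x/s)$ with
$s\in S\cup c^{-1}S$ are independent. With probability at least
$1-\epsilon/(2|C|)$ the smallest of them occurs at some
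$s\in S\cap c^{-1}S$, and then $\sigma(x)=s$ and $\sigma(cx)=cs$. So for
some $h$, the set of $x\in[\epsilon/2,1]$ at which one of the required
identities fails has measure at most $\epsilon/2$. Let $E$ be the union
of this set and $(0,\epsilon/2)$. $\qed$

\paragraph{Proof of Theorem \ref{transfer}:} Fix the list and
$0<\epsilon<1$. In this proof the constants in $O(\cdot)$ depend only
on the list. The terms $o(1)$, and the word ``bounded'', may depend also
on $\epsilon$, but not on the coloring.

We start with some normalizations. A system with no integer solution
may be ignored. Otherwise its integer solutions are parametrized
bijectively as $(\psi_1(y),\ldots,\psi_p(y))$ with $y\in\Z^m$, where
$m=p-\ell$ and the $\psi_j$ are affine forms. Let $B\geq1$ bound the
absolute values of the constant terms of all the forms arising from the
list. All the $y$ counted below lie in a cube of side $O(n)$, and a
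non-constant form takes any given value at $O(n^{m-1})$ points of this
cube. A constant form either makes the statistic zero, or tests the
color of a fixed element of $[B]$. We can always modify $\chi'$ so that
it agrees with $\chi$ on $[B]$, and this has a negligible effect on the
conditions involving the other forms. Hence we may delete the constant
forms and assume that $m\geq1$.

Divide the forms of each statistic into classes $\kappa$, according to
the proportionality of their linear parts. For $j\in\kappa$ write
$\psi_j=c_j\phi_\kappa+b_j$, where $\phi_\kappa$ is a primitive linear
form and $c_j$ is a non-zero integer. If a class contains coefficients
$c_j$ of both signs, then its forms can all be positive only when
$|\phi_\kappa(y)|\leq B$. Such a statistic is $O(1/n)$ and may be
ignored. So we may assume that all $c_j$ are positive. Apply Claim
\ref{rokhlin} to the set of all the $c_j$, and put
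$L=\lceil B/\epsilon\rceil$.

We now define the packing. The {\em address} of $x\in[n]$ is the triple
$(s,u,t)$ given by
$$
s=\sigma(x/n),\qquad x=sLu+t,\qquad 0\leq t<sL\;.
$$
Let $W$ be the set of all $A$-valued functions on
$\{(s,t):s\in S,\ 0\leq t<sL\}$. A coloring $\omega:[n]\to W$ defines a
coloring $\chi_\omega:[n]\to A$ by $\chi_\omega(x)=\omega(u)(s,t)$. The
boundedly many $x$ with $u=0$ receive some fixed color. Every
$\chi:[n]\to A$ agrees with some $\chi_\omega$ on all but boundedly
many integers, as we can take $\omega(u)(s,t)=\chi(sLu+t)$ whenever
$sLu+t\leq n$.

We claim that for every $T$ in the list there are non-degenerate
statistics $\tau_1,\ldots,\tau_R$, independent of $n$ and $\omega$, with
\begin{equation}\label{packing}
T(\chi_\omega)=\tau_1(\omega)+\cdots+\tau_R(\omega)+O(\epsilon)+o(1)\;.
\end{equation}
This will complete the proof. Indeed, given $\chi$ we pass to $\omega$,
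apply Lemma \ref{mainstep} to all the $\tau_i$ with error $\epsilon$
divided by their number, and obtain $\omega':[n']\to W$. Then
$\chi'=\chi_{\omega'}$ satisfies $|T(\chi)-T(\chi')|=O(\epsilon)$ for
all large $n,n'$.

To prove (\ref{packing}), fix a class $\kappa$ and let
$c_\kappa=\max_{j\in\kappa}c_j$. Say that an integer $v$ is {\em good}
for $\kappa$ if $v/n\in(0,1/c_\kappa]\setminus E$ and its address
$(s,u,t)$ satisfies $B\leq t<sL-B$. At most $3\epsilon n+o(n)$ integers
$v$ are not good and yet satisfy $c_jv+b_j\in[n]$ for all $j\in\kappa$.
So up to an error of $O(\epsilon)+o(1)$ we may count only those $y$ for
which every $\phi_\kappa(y)$ is good. If $v$ is good and $j\in\kappa$,
then $\sigma(c_jv/n)=c_js$ and
$$
c_jv+b_j=(c_js)Lu+(c_jt+b_j),\qquad 0\leq c_jt+b_j<c_jsL\;.
$$
As $\sigma$ has finitely many discontinuities, it follows that for all
but boundedly many good $v$, we have $u\geq1$ and $c_jv+b_j$ is an
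element of $[n]$ with address $(c_js,u,c_jt+b_j)$. The middle entry of
this address does not depend on $j$. Hence the conditions imposed by
the class $\kappa$ say precisely that $\omega(u)$ belongs to
$$
W_{\kappa,s,t}=\{w\in W~:~w(c_js,c_jt+b_j)=a_j \mbox{ for all }
j\in\kappa\}\;.
$$

Partition $(0,1/c_\kappa]\setminus E$ into finitely many intervals on
which $\sigma$ is constant, and let $Q=L\prod_{s\in S}s$. Split the
count according to the residue $\rho$ of $y$ modulo $Q$, and according
to the intervals $J_\kappa$ that contain the numbers
$\phi_\kappa(y)/n$. In each part write $y=Qz+\rho$, and let
$(s_\kappa,u_\kappa,t_\kappa)$ be the address of $\phi_\kappa(y)$. Then
$s_\kappa$ and $t_\kappa$ are constant, and
$$
u_\kappa=\frac{Q}{s_\kappa L}\,\phi_\kappa(z)
+\frac{\phi_\kappa(\rho)-t_\kappa}{s_\kappa L}
$$
is an affine form in $z$. The forms $u_\kappa$ satisfy the requirements
of Definition \ref{nondeg}. Apart from boundedly many values of
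$u_\kappa$, the condition $\phi_\kappa(y)/n\in J_\kappa$ is the same as
$u_\kappa/n\in J_\kappa/(s_\kappa L)$. Summing over the parts in which
$B\leq t_\kappa<s_\kappa L-B$ for every $\kappa$, and over the choices
of $w_\kappa\in W_{\kappa,s_\kappa,t_\kappa}$, we get (\ref{packing}).
$\qed$

\subsection{Overview of the Proof of Lemma \ref{mainstep}}

Adding auxiliary variables turns a non-degenerate statistic into a
count of weighted hypergraphs, and shows that it is controlled by a
Gowers norm. By the inverse theorem for these norms we may then replace
the coloring by a nilsequence, which is described by a bounded vector
$\alpha$ of real parameters. It remains to choose new parameters
$\alpha'$ that behave in $[n']$ the way $\alpha$ behaves in $[n]$.

For a function of $\alpha x$ modulo 1 this is easy. If, say,
$\alpha=1/3+5/n$, we take $\alpha'=1/3+5/n'$, and if $\alpha$ is far
from rationals of small height we keep it. For general systems the
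relevant relations are not linear. The number of solutions can depend
on whether a determinant $\alpha_1\alpha_4-\alpha_2\alpha_3$ is very
close to a rational, which is the difficulty addressed in
\cite{Altman}. Several such relations may hold at once, and we must
rescale all of them.

We will not try to solve these relations. We show that the statistics
depend only on the limits of the numbers $n^jP(\alpha)$, where $P$ is a
rational polynomial. Prescribing finitely many of these numbers
approximately is a semialgebraic condition on $(\alpha,n)$. By the
Tarski--Seidenberg theorem, such a condition that can be met for
arbitrarily large $n$ can be met for {\em all} large $n$. Tame geometry
was applied to other questions on nilmanifolds by Peterzil and
Starchenko \cite{PS}.

\section{Proof of Lemma \ref{mainstep}}\label{secmain}

Fix a finite list of non-degenerate statistics with color set $W$, and
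an integer $d\geq2$ such that each of them has at most $d+1$ forms. Let
$\Delta\subseteq\R^W$ be the simplex of probability vectors. We identify
a color with a vertex of $\Delta$, and extend the statistics to
functions $F:[n]\to\Delta$ by
$$
\tau(F)=n^{-m}\sum_{z\in\Z^m}\prod_{j=1}^k
1_{I_j}(\psi_j(z)/n)\,F_{w_j}(\psi_j(z))\;.
$$
Since the linear parts span, there is an even integer $K$ such that
every $z$ with all $\psi_j(z)\in[n]$ lies in $[-Kn,Kn]^m$.

We use the Gowers norms with the usual normalization. For
$h:[n]\to\R$, extended by zero, $\|h\|_{U^d[n]}$ is
$\|h\|_{U^d(\Z_P)}/\|1_{[n]}\|_{U^d(\Z_P)}$, where $P\geq2^dn$ is
arbitrary. The first claim is a generalized von Neumann inequality, as
in \cite{GTlin}. Its proof resembles a simple form of the hypergraph
representation in \cite{Sh}.

\begin{claim}\label{neumann}
For every $\epsilon>0$ there is a $\delta>0$ such that the following
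holds for large $n$. If $F,F':[n]\to\Delta$ satisfy
$\|F_w-F'_w\|_{U^d[n]}\leq\delta$ for all $w\in W$, then
$|\tau(F)-\tau(F')|\leq\epsilon$ for every $\tau$ in the list.
\end{claim}

\paragraph{Proof:} By telescoping it is enough to bound
$n^{-m}\sum_z\prod_jf_j(\psi_j(z))$, where the $f_j$ are supported on
$[n]$ and bounded by 1, and one of them, say $f_1$, equals $h1_J$ with
$J$ an interval, $|h|\leq1$ and $\|h\|_{U^d[n]}\leq\delta$.

Choose a prime $P=O(n)$, larger than a suitable constant multiple of
$n$. We require that $P\geq2^dn$, that the cube $[-2Kn,2Kn]^m$ embed in
$\Z_P^m$, and that for $z$ in this cube, $\psi_j(z)$ be congruent to an
element of $[n]$ only if it lies in $[n]$. Let $\Upsilon$ be the
convolution, on $\Z_P^m$, of the indicator of $[-3Kn/2,3Kn/2]^m$ with
the uniform measure on $[-Kn/2,Kn/2]^m$. Our sum equals
$$
(P/n)^m\,\E_{z\in\Z_P^m}\Upsilon(z)\prod_jf_j(\psi_j(z))\;.
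$$
By Cauchy--Schwarz and Parseval, the Fourier coefficients of $\Upsilon$
have absolute sum $O(1)$. As the linear parts span modulo $P$, every
character of $z$ is a constant times a product of characters of the
$\psi_j(z)$. These can be absorbed in the $f_j$ without changing their
$U^d$ norms. So it is enough to consider $\E_z\prod_jf_j(\psi_j(z))$,
where the $f_j$ may now be complex.

For $2\leq j\leq k$ fix $v_j\in\Z^m$ on which the linear part of
$\psi_j$ vanishes and that of $\psi_1$ does not. Introduce auxiliary
variables $y_2,\ldots,y_k\in\Z_P$ and substitute
$z=z_0+y_2v_2+\cdots+y_kv_k$. For fixed $z_0$, think of $y_j$ as a
vertex in the $j$-th class of a hypergraph. For $j\geq2$ the factor
$f_j(\psi_j(z))$ is the weight of an edge that misses the $j$-th class.
Applying Cauchy--Schwarz once in each class removes these edges. Since
each $y_j$ has a non-zero coefficient in $\psi_1(z)$, the resulting
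bound is $\|f_1\|_{U^{k-1}(\Z_P)}\leq\|f_1\|_{U^d(\Z_P)}$. If $k=1$ the
last bound is immediate.

Finally, for $0<\theta<1$ let $\varrho$ be the convolution of $1_J$ with
the uniform measure on an interval of length $\lceil\theta P\rceil$. Its
Fourier coefficients have absolute sum at most $\theta^{-1/2}$, and
$\E|1_J-\varrho|=O(\theta)$ for large $n$. Therefore
$\|h1_J\|_{U^d(\Z_P)}\leq\theta^{-1/2}\delta+O(\theta^{1/2^d})$. Choose
$\theta$ and then $\delta$ small enough. $\qed$

\bigskip

A {\em nilmanifold} is a quotient $H/\Lambda$, where $H$ is a connected
and simply connected nilpotent Lie group and $\Lambda$ is a lattice. We
write $\h$ for the Lie algebra of $H$, and $\h_\Q$ for the rational
span of $\log\Lambda$. We use the following facts of Mal'cev, for which
see \cite[Chapter 5]{CG}. The space $\h_\Q$ is a rational form of the
Lie algebra $\h$. For every $Z\in\h_\Q$, some positive integer multiple
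of $Z$ lies in $\log\Lambda$. A subgroup whose Lie algebra is a rational
subspace, such as a term of the lower central series, meets $\Lambda$
in a lattice. We also need two deeper results.

\begin{theo}[Green, Tao and Ziegler \cite{GTZ}]\label{inverse}
For every $d\geq2$ and $\delta>0$ there are constants $\eta,C>0$ and a
finite list of nilmanifolds, each with a fixed metric, with the
following property. If $h:[n]\to[-1,1]$ has
$\|h\|_{U^d[n]}\geq\delta$, then there are $G/\Gamma$ in the list,
$a,b\in G$ and a $C$-Lipschitz function $\varphi:G/\Gamma\to[-1,1]$
such that $\E_{x\in[n]}h(x)\varphi(a^xb\Gamma)\geq\eta$.
\end{theo}

\begin{theo}[Green and Tao {\cite[Theorem 8.6]{GT}}]\label{leibman}
Fix a nilmanifold $H/\Lambda$ and $m,D\geq1$. Let $N_i\to\infty$, and
let $g_i:\Z^m\to H$ be maps such that $\log g_i$ is a polynomial of
degree at most $D$. Suppose that the points $g_i(z)\Lambda$,
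$z\in[N_i]^m$, do not become equidistributed in $H/\Lambda$. Then there
is a non-zero linear functional $\xi$ on $\h$, vanishing on $[\h,\h]$
and integral on $\log\Lambda$, such that along a subsequence
$\xi(\log g_i(z))$ is the sum of a constant, an integer-valued
polynomial of degree at most $D$, and a polynomial in which the
coefficient of each monomial $z^\beta$ is
$O(N_i^{-|\beta|})$.\footnote{We need only boxes with equal sides; see
the erratum to \cite{GT}. The theorem is stated there for sequences
adapted to a filtration. Our $g_i$ are adapted to the filtration whose
$j$-th term is the $\lceil j/D\rceil$-th term of the lower central
series of $H$.}
\end{theo}

We first replace colorings by nilsequences. The iteration below is the
boosting argument of Trevisan, Tulsiani and Vadhan \cite{TTV}.

\begin{claim}\label{regular}
Let $\omega_i:[n_i]\to W$ be colorings and let $\delta>0$. After passing
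to a subsequence, there are a nilmanifold $G/\Gamma$, a continuous
$\Phi:G/\Gamma\to\Delta$ and elements $a_i,b_i\in G$ such that
$F_i(x)=\Phi(a_i^xb_i\Gamma)$ satisfies
$\|(\omega_i-F_i)_w\|_{U^d[n_i]}\leq\delta$ for all $i$ and $w$.
\end{claim}

\paragraph{Proof:} Fix $i$, and start with any constant function $F$
taking values in $\Delta$. Suppose that
$\|(\omega_i-F)_w\|_{U^d[n_i]}\geq\delta/2$ for some $w$. Apply Theorem
\ref{inverse} to this coordinate, and replace $F(x)$ by the point of
$\Delta$ nearest to $F(x)+\eta\varphi(a^xb\Gamma)e_w$, where $e_w$ is
the vertex corresponding to $w$. The nearest point map is 1-Lipschitz
and fixes $\omega_i(x)$. Hence $\E_x|\omega_i(x)-F(x)|^2$ drops by at
least $2\eta^2-\eta^2=\eta^2$. It is initially at most 2, so the
process stops after at most $2/\eta^2$ steps.

Pass to a subsequence along which the number of steps, and the color
and nilmanifold used in each step, do not depend on $i$. By the
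Arzel\`a--Ascoli theorem we may also assume that the functions
$\varphi$ used in each step converge uniformly. Let $G/\Gamma$ be the
product of these nilmanifolds. The final function is
$\Phi_i(a_i^xb_i\Gamma)$, where the maps $\Phi_i:G/\Gamma\to\Delta$
converge uniformly to a continuous map $\Phi$. This proves the claim for
all large $i$. $\qed$

\bigskip

A {\em polynomial family} in a nilmanifold $H/\Lambda$ is a map
$(\alpha,z)\mapsto g_\alpha(z)\in H$, with $\alpha\in\R^e$ and
$z\in\R^m$, such that $\log g_\alpha(z)$ is a polynomial in
$(\alpha,z)$ with coefficients in $\h_\Q$. By the
Baker--Campbell--Hausdorff formula, products and inverses of polynomial
families are again polynomial families. It is important for us that the
parameters can be kept bounded.

\begin{claim}\label{bounded}
For every nilmanifold $G/\Gamma$ there are a polynomial family
$g_\alpha(x)$ in one variable $x$, and a bounded set of parameters, such
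that for all $a,b\in G$ some $\alpha$ in this set satisfies
$a^xb\Gamma=g_\alpha(x)\Gamma$ for all $x\in\Z$.
\end{claim}

\paragraph{Proof:} Let $G=G_0=G_1\supseteq G_2\supseteq\cdots\supseteq
G_{s+1}=\{1\}$ be the lower central series. The sequences
\begin{equation}\label{taylor}
x\mapsto a_0\,a_1^{\binom{x}{1}}a_2^{\binom{x}{2}}\cdots
a_s^{\binom{x}{s}},\qquad a_j\in G_j,
\end{equation}
form a group under pointwise multiplication (see \cite{Leib} and
\cite[Section 6]{GT}), which contains $a^xb=b(b^{-1}ab)^x$. The
coefficients $a_0,\ldots,a_j$ are determined by the values at
$0,\ldots,j$. Multiplying (\ref{taylor}) on the right by
$\gamma^{\binom{x}{j}}$, where $\gamma\in\Gamma\cap G_j$, therefore
preserves $a_0,\ldots,a_{j-1}$ and replaces $a_j$ by $a_j\gamma$. It
does not change any of the cosets modulo $\Gamma$. Doing this for
$j=0,\ldots,s$ in turn, we bring each $a_j$ into a fixed compact set.
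The logarithm of (\ref{taylor}) is then a polynomial in $x$ of bounded
degree with bounded coefficients. Let $\alpha$ list the coordinates of
these coefficients in a rational basis. $\qed$

\begin{definition}[Profile]
Let $\alpha_i$ be a bounded sequence in $\R^e$, and let $n_i\to\infty$
be integers. The sequence $(\alpha_i,n_i)$ {\em has a profile} if
$$
\lim_{i\to\infty}n_i^{\,j}P(\alpha_i)\in[-\infty,\infty]
$$
exists for every $P\in\Q[X_1,\ldots,X_e]$ and every integer $j\geq0$.
Its {\em profile} is the collection of these limits.
\end{definition}

As there are countably many pairs $(P,j)$, every such sequence has a
subsequence that has a profile. The next claim shows that the profile
determines the limiting distribution of a polynomial family. Its proof
runs the factorization procedure of \cite{GT}, and checks that each
step can be read off from the profile.

\begin{claim}\label{determined}
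Let $g$ be a polynomial family in $H/\Lambda$, and let $\Theta$ be a
continuous function of compact support on $\R^m\times H/\Lambda$. If
$(\alpha_i,n_i)$ has a profile, then
\begin{equation}\label{average}
n_i^{-m}\sum_{z\in\Z^m}\Theta\big(z/n_i,\ g_{\alpha_i}(z)\Lambda\big)
\end{equation}
converges to a limit that depends on the sequence only through its
profile.
\end{claim}

\paragraph{Proof:} We use induction on $\dim H$. For $\dim H=0$ the
expression is a Riemann sum. Let $D$ bound the degree of $\log g$.

Let $\xi$ be a non-zero linear functional on $\h$ that vanishes on
$[\h,\h]$ and is rational on $\h_\Q$. Then $\xi\circ\log$ is a
homomorphism $H\to\R$, and we can write
$$
\xi(\log g_\alpha(z))=\sum_{|\beta|\leq D}P_\beta(\alpha)z^\beta
$$
with rational polynomials $P_\beta$. An {\em obstruction} consists of
such a $\xi$, together with rational numbers $r_\beta$ for
$0<|\beta|\leq D$, for which all the limits
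\begin{equation}\label{obstruction}
c_\beta=\lim_{i\to\infty}n_i^{|\beta|}\big(P_\beta(\alpha_i)-r_\beta\big)
\end{equation}
are finite. The profile determines which pairs $(\xi,(r_\beta))$ are
obstructions, and it determines their numbers $c_\beta$.

Suppose first that there is no obstruction. We claim that the points
$g_{\alpha_i}(z)\Lambda$ become equidistributed when $z$ ranges over
any sequence of cubes $z_i+[N_i]^m$, where $z_i\in\Z^m$,
$|z_i|=O(n_i)$, and $N_i$ is comparable to $n_i$. If not, apply Theorem
\ref{leibman} to $g_{\alpha_i}(z_i+z)$, and then translate the variable
back by $z_i$. The integer-valued polynomial remains integer-valued, so
its coefficients lie in $\frac{1}{D!}\Z$. Since $|z_i|=O(n_i)$, the
coefficient of $z^\beta$ in the last summand is still
$O(n_i^{-|\beta|})$. Thus along a subsequence, for every $\beta\neq0$,
$$
P_\beta(\alpha_i)=r_{\beta,i}+O(n_i^{-|\beta|}),\qquad
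r_{\beta,i}\in\tfrac{1}{D!}\Z\;.
$$
The $\alpha_i$ are bounded, so along a further subsequence each
$r_{\beta,i}$ is a constant $r_\beta$. The limits (\ref{obstruction})
exist along the whole sequence and are finite along this subsequence,
which gives an obstruction. This contradiction proves the
equidistribution. Dividing $\R^m$ into small cubes and using the
uniform continuity of $\Theta$, we see that (\ref{average}) tends to
the integral of $\Theta$ against the product of Lebesgue measure and
the Haar probability measure.

Suppose now that there is an obstruction, and fix one. Choose
$Z\in\h_\Q$ with $\xi(Z)=1$, put
$r(z)=\sum_{\beta\neq0}r_\beta z^\beta$, and define
$$
f_\alpha(z)=\exp\big((\xi(\log g_\alpha(z))-r(z))Z\big),\qquad
\gamma(z)=\exp(r(z)Z),\qquad
g'_\alpha=f_\alpha^{-1}\,g_\alpha\,\gamma^{-1}\;.
$$
Then $g'$ is a polynomial family with values in the subgroup
$H'=\exp(\ker\xi)$, whose dimension is $\dim H-1$. Let
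$c_0=\lim P_0(\alpha_i)$, which is finite because the $\alpha_i$ are
bounded. By (\ref{obstruction}),
$$
f_{\alpha_i}(n_iy)\ \longrightarrow\
f(y)=\exp\Big(\sum_{\beta}c_\beta y^\beta Z\Big)
$$
uniformly on compact sets of $y\in\R^m$, and $f$ is determined by the
profile.

Since $r$ has rational coefficients and a multiple of $Z$ lies in
$\log\Lambda$, there is an integer $q\geq1$ such that
$\gamma(z)\Lambda$ depends only on $z\in\Z^m$ modulo $q$. For
$\rho\in\{0,\ldots,q-1\}^m$ let
$\Lambda_\rho=H'\cap\gamma(\rho)\Lambda\gamma(\rho)^{-1}$. Conjugation
by $\gamma(\rho)$ preserves $\h_\Q$, so $\Lambda_\rho$ is a lattice in
$H'$ whose rational form is $\h_\Q\cap\ker\xi$. The function
$$
\Theta_\rho(y,h\Lambda_\rho)=\Theta\big(qy,\ f(qy)\,h\,\gamma(\rho)\Lambda\big)
$$
is well defined, continuous and compactly supported on
$\R^m\times H'/\Lambda_\rho$. For $z\in\Z^m$ we have
$$
g_{\alpha_i}(qz+\rho)\Lambda=
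f_{\alpha_i}(qz+\rho)\,g'_{\alpha_i}(qz+\rho)\,\gamma(\rho)\Lambda\;,
$$
so (\ref{average}) differs by $o(1)$ from
$$
\sum_\rho n_i^{-m}\sum_{z\in\Z^m}
\Theta_\rho\big(z/n_i,\ g'_{\alpha_i}(qz+\rho)\Lambda_\rho\big)\;.
$$
Each $g'_\alpha(qz+\rho)$ is a polynomial family in $H'/\Lambda_\rho$.
For two sequences with the same profile we can use the same
obstruction, and hence the same families and the same functions
$\Theta_\rho$. The claim now follows from the induction hypothesis.
$\qed$

\bigskip

The following claim is the step in which we pass from a sparse sequence
of lengths to all lengths.

\begin{claim}\label{alln}
If $(\alpha_i,n_i)$ has a profile, then there is a bounded sequence
$(\alpha'_n)_{n\geq1}$ such that $(\alpha'_n,n)$ has the same profile.
\end{claim}

\paragraph{Proof:} Let $|\alpha_i|\leq B$ for all $i$. Enumerate the
pairs $(P,j)$ as $(P_1,j_1),(P_2,j_2),\ldots$, and let
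$\lambda_1,\lambda_2,\ldots$ be the corresponding limits. For
$R\geq1$, let $V_{t,R}$ be the interval
$(\lambda_t-1/R,\lambda_t+1/R)$ if $\lambda_t$ is finite, and the
half-line $(R,\infty)$ or $(-\infty,-R)$ if $\lambda_t$ is $\infty$ or
$-\infty$. Consider
$$
Y_R=\{\nu\in\R~:~\mbox{some } \alpha \mbox{ with } |\alpha|\leq B
\mbox{ has } \nu^{j_t}P_t(\alpha)\in V_{t,R} \mbox{ for all }
t\leq R\}\;.
$$
This is a projection of a semialgebraic set. By the Tarski--Seidenberg
theorem \cite[Section 2.2]{BCR}, it is a finite union of points and
intervals. It contains $n_i$ for all large $i$, so it contains a
half-line $[\nu_R,\infty)$. We may assume that $\nu_R$ increases to
infinity. For $\nu_R\leq n<\nu_{R+1}$ let $\alpha'_n$ be a witness to
$n\in Y_R$, and for $n<\nu_1$ put $\alpha'_n=0$. Then
$n^{j_t}P_t(\alpha'_n)\to\lambda_t$ for every $t$. $\qed$

\begin{claim}\label{round}
For every $F:[n]\to\Delta$ there is a coloring $\omega:[n]\to W$ with
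$\tau(\omega)=\tau(F)+O(n^{-1/2})$ for every $\tau$ in the list.
\end{claim}

\paragraph{Proof:} Choose the colors $\omega(x)$ independently, with
distributions $F(x)$. Only $O(n^{m-1})$ points $z\in[-Kn,Kn]^m$ give
two of the forms the same value, so
$\E\,\tau(\omega)=\tau(F)+O(1/n)$. Changing one color changes
$\tau(\omega)$ by $O(1/n)$, so its variance is $O(1/n)$ by the
Efron--Stein inequality. Now apply Chebyshev's inequality and a union
bound over the list. $\qed$

\paragraph{Proof of Lemma \ref{mainstep}:} Suppose that the list fails
to have the transference property. Then there are $\epsilon>0$,
integers $n_i,n'_i\to\infty$ and colorings $\omega_i$ of $[n_i]$, such
that no coloring of $[n'_i]$ has all its statistics within $\epsilon$
of those of $\omega_i$. For $G/\Gamma$, $\Phi$ and $g$ as in Claims
\ref{regular} and \ref{bounded}, write $F_{\alpha,n}$ for the function
$x\mapsto\Phi(g_\alpha(x)\Gamma)$ on $[n]$. By these two claims and
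Claim \ref{neumann}, after passing to a subsequence there is a bounded
sequence $\alpha_i$ with
\begin{equation}\label{model}
|\tau(\omega_i)-\tau(F_{\alpha_i,n_i})|\leq\epsilon/2
\end{equation}
for every $\tau$ in the list. We may assume that $(\alpha_i,n_i)$ has a
profile. By Claim \ref{alln} there are $\alpha''_i=\alpha'_{n'_i}$ such
that $(\alpha''_i,n'_i)$ has the same profile.

Fix $\tau$, with forms $\psi_j$ whose linear parts are
$\dot\psi_j$. The map
$$
(\alpha,z)\mapsto\big(g_\alpha(\psi_1(z)),\ldots,g_\alpha(\psi_k(z))\big)
$$
is a polynomial family in $G^k/\Gamma^k$. Up to an error of $O(1/n)$,
the number $\tau(F_{\alpha,n})$ is the expression (\ref{average}) for
this family, with
$$
\Theta\big(y,(x_1,\ldots,x_k)\big)=
\prod_{j=1}^k1_{I_j}(\dot\psi_j(y))\,\Phi_{w_j}(x_j)\;.
$$
The dependence on $y$ is through the indicator of a bounded polytope.
This indicator lies between two continuous functions of compact support
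whose integrals are arbitrarily close, and $0\leq\Phi_w\leq1$. So the
conclusion of Claim \ref{determined} holds for this $\Theta$ as well,
and
$$
\tau(F_{\alpha_i,n_i})-\tau(F_{\alpha''_i,n'_i})\longrightarrow0\;.
$$
Apply Claim \ref{round} to $F_{\alpha''_i,n'_i}$. By (\ref{model}), for
large $i$ we obtain a coloring of $[n'_i]$ whose statistics are all
within $\epsilon$ of those of $\omega_i$. This is a contradiction.
$\qed$

\section{Concluding Remarks and Open Problems}\label{concluding}

\begin{itemize}

\item Theorem \ref{transfer} gives the existence of other limits as
well. For every system and every $r$, the minimum number of
monochromatic solutions in an $r$-coloring of $[n]$, divided by
$n^{p-\ell}$, converges. Indeed, this number is a sum of $r$ statistics
of the form (\ref{stat}). In particular the constant in Graham's
problem on monochromatic 3-term progressions \cite{PRS} exists, and so
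does its analogue for progressions of any length and any number of
colors.

\item For a homogeneous system and $0\leq\mu\leq1$, the minimum number
of solutions in a subset of $[n]$ of size at least $\mu n$, divided by
$n^{p-\ell}$, also converges. To see this, transfer a minimizing set
and then add at most $\epsilon n'+1$ elements to restore its density.
This is the analogue for intervals of the results of
\cite{Croot,CS2}.

\item The family in Theorem \ref{main} has to be finite. If $\F$
consists of the equations $x=c$, where $c$ ranges over a set of
integers with no density, then $\ex(n,\F)/n$ does not converge.

\item Our proof uses compactness and gives no rate of convergence. It
would be interesting to obtain an explicit $n_0$ in Theorem
\ref{transfer}. Together with explicit bounds in Theorem \ref{removal},
this would give an algorithm for approximating the limit in Theorem
\ref{main}.

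\item In Theorem \ref{main} the right hand sides are fixed. Equations
modulo a prime $P$ correspond to right hand sides that grow with $P$,
and for these the parameters of the nilsequences need not stay bounded.
So our argument does not remove the finite complexity assumption from
\cite{CS2}, and we leave this as a problem. Another natural problem is
to extend Theorem \ref{main} to subsets of $[n]^2$ and equations whose
coefficients are $2\times2$ matrices. Such systems include corners,
which are not controlled by the Gowers norms used here.

\end{itemize}

\begin{thebibliography}{99}

\bibitem{Altman} D. Altman, A non-flag arithmetic regularity lemma and
counting lemma, arXiv:2209.14083.

\bibitem{BHKLS} A. Baltz, P. Hegarty, J. Knape, U. Larsson and
T. Schoen, The structure of maximum subsets of $\{1,\ldots,n\}$ with no
solutions to $a+b=kc$, Electron. J. Combin. 12 (2005).

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\em Real Algebraic
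Geometry}, Springer, 1998.

\bibitem{Broder} A. Broder, On the resemblance and containment of
documents, Proc. Compression and Complexity of Sequences (1997).

\bibitem{CS1} P. Candela and O. Sisask, On the asymptotic maximal
density of a set avoiding solutions to linear equations modulo a prime,
Acta Math. Hungar. 132 (2011).

\bibitem{CS2} P. Candela and O. Sisask, Convergence results for systems
of linear forms on cyclic groups and periodic nilsequences, SIAM J.
Discrete Math. 28 (2014).

\bibitem{CG} L. Corwin and F. Greenleaf, {\em Representations of
Nilpotent Lie Groups and Their Applications, Part I}, Cambridge
University Press, 1990.

\bibitem{Croot} E. Croot, The minimal number of three-term arithmetic
progressions modulo a prime converges to a limit, Canad. Math. Bull. 51
(2008).

\bibitem{GSW} R. Graham, J. Spencer and H. Witsenhausen, On extremal
density theorems for linear forms, in {\em Number Theory and Algebra},
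Academic Press, 1977.

\bibitem{Green} B. Green, A Szemer\'edi-type regularity lemma in abelian
groups, with applications, Geom. Funct. Anal. 15 (2005).

\bibitem{GTlin} B. Green and T. Tao, Linear equations in primes, Ann.
of Math. 171 (2010).

\bibitem{GT} B. Green and T. Tao, The quantitative behaviour of
polynomial orbits on nilmanifolds, Ann. of Math. 175 (2012); erratum,
Ann. of Math. 179 (2014).

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, An inverse theorem for
the Gowers $U^{s+1}[N]$-norm, Ann. of Math. 176 (2012).

\bibitem{Heg} P. Hegarty, Extremal subsets of $\{1,\ldots,n\}$ avoiding
solutions to linear equations in three variables, Electron. J. Combin.
14 (2007).

\bibitem{HO} P. Hegarty and D. Ognissanti, On $k$-sum-free subsets of
$\{-n,\ldots,n\}$, arXiv:2611.41617.

\bibitem{KSV} D. Kr\'al', O. Serra and L. Vena, A removal lemma for
systems of linear equations over finite fields, Israel J. Math. 187
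(2012).

\bibitem{Leib} A. Leibman, Polynomial sequences in groups, J. Algebra
201 (1998).

\bibitem{PRS} P. Parrilo, A. Robertson and D. Saracino, On the
asymptotic minimum number of monochromatic 3-term arithmetic
progressions, J. Combin. Theory Ser. A 115 (2008).

\bibitem{PS} Y. Peterzil and S. Starchenko, O-minimal flows on
nilmanifolds, Duke Math. J. 170 (2021).

\bibitem{Ruzsa} I. Z. Ruzsa, Solving a linear equation in a set of
integers II, Acta Arith. 72 (1995).

\bibitem{Sh} A. Shapira, A proof of Green's conjecture regarding the
removal properties of sets of linear equations, J. London Math. Soc. 81
(2010).

\bibitem{Sz} E. Szemer\'edi, On sets of integers containing no $k$
elements in arithmetic progression, Acta Arith. 27 (1975).

\bibitem{TTV} L. Trevisan, M. Tulsiani and S. Vadhan, Regularity,
boosting, and efficiently simulating every high-entropy distribution,
Proc. 24th IEEE Conference on Computational Complexity (2009).

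\end{thebibliography}

\end{document}
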